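\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\HT}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Hilbert Transform Pairs and the Quantum Query Complexity of Ordered Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the number of quantum queries needed to search a sorted list of $n$ items, up to the constant in the second-order term. For exact algorithms, and for algorithms that err with probability at most $1/40$, this number is $\frac1\pi\ln n+\Theta((\ln n)^{1/3})$. The starting point is that the spectra of a state before and after a comparison form a Hilbert transform (HT) pair. We characterize the moduli of such pairs, and obtain the algorithm from a pair whose two members are, in effect, dilates of one another by a factor close to $\e^{\pi}$.

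The same correspondence gives lower bounds for arbitrary algorithms. We show that the leading term $\frac1\pi\ln n$ does not change when any fixed error probability below one is allowed. For algorithms limited to $\kappa\ln n$ queries, with $\kappa<1/\pi$, we find the optimal success probability to within a logarithmic factor.
\end{abstract}

\section{INTRODUCTION}

Ordered search is the task of locating a target in a sorted list of $n$ items by comparisons. Binary search needs about $\log_2 n$ of them. A quantum computer can save a constant factor, and no more, and the size of the saving has been studied since the late 1990s. Farhi, Goldstone, Gutmann and Sipser \cite{FGGS} introduced translation-invariant algorithms and obtained an exact algorithm with about $0.526\log_2 n$ queries. Numerical solutions of their program for larger lists reduced the constant to $0.433$ \cite{CLP} and then to $0.390$ \cite{CCKS}. Ben-Or and Hassidim \cite{BH} brought the expected number of queries below $\frac13\log_2 n$.

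In the other direction, Ambainis \cite{Amb} proved a bounded-error lower bound of $\frac1{12}\log_2 n-O(1)$. H{\o}yer, Neerbek and Shi \cite{HNS} used the norm of the Hilbert matrix to show that error probability $\varepsilon\leqslant 1/2$ requires at least
\begin{equation}\label{hns}
\big(1-2\sqrt{\varepsilon(1-\varepsilon)}\big)\,\frac{\ln n-1}{\pi}
\end{equation}
queries. For $\varepsilon=0$ this is about $0.221\log_2 n$. Childs and Lee \cite{CL} proved that the adversary method, even with negative weights, cannot improve that bound by more than an additive constant.

We also recall a 2026 announcement by Carolan and Childs of zero-error and exact algorithms with $\frac1\pi\ln n+o(\log n)$ queries, based on a continuum relaxation and on the program of \cite{FGGS}. We have not been able to consult or verify it, and no result from it is used below. In view of it, we claim no priority for the leading term of the upper bound. Such an upper bound leaves three questions. Is the bound of \cite{HNS} attained up to an additive constant, and if not, how large is the gap? Does bounded error lower the leading constant, as \eqref{hns} would permit? What can be achieved with fewer queries?

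\subsection{Motivation}

Our approach resembles the construction of HT pairs of wavelets by Chaudhury and Unser \cite{CU}. They use, as we do, the facts that the HT commutes with dilations and translations, and that an HT pair combines into a function with a one-sided spectrum. Their main device is to discard the poorly localized HT of a scaling function. They replace it by a well-localized function of the same type, a shifted B-spline in the simplest case, and a unitary filter accounts for the difference.

Ordered search has the same structure, with space and frequency interchanged. A comparison multiplies the state by a sign function, and so applies the HT to its spectrum. Repeating this operation moves the state towards fine scales, but also disperses it over many scales. We therefore replace the state, after each comparison, by a dilate of one fixed state that is well localized in scale. The unitary operation between two queries accounts for the difference. The number of queries is then governed by the largest dilation for which the replacement is possible.

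\subsection{Our Contribution}

Let $T_\varepsilon(n)$ be the least number of queries with which every target is found with probability at least $1-\varepsilon$. We prove that, for $0\leqslant\varepsilon\leqslant 1/40$ and all large $n$,
\begin{equation}\label{main}
\frac1\pi\ln n+\frac18(\ln n)^{1/3}\;\leqslant\;T_\varepsilon(n)\;\leqslant\;\frac1\pi\ln n+C(\ln n)^{1/3},
\end{equation}
where $C$ is an absolute constant. In particular, the complexity of exact search exceeds the best adversary bound by an unbounded amount.

Next, we remove the dependence on $\varepsilon$ from the leading term of \eqref{hns}. For every fixed $\varepsilon<1$, we have $T_\varepsilon(n)=\frac1\pi\ln n+O((\ln n)^{1/3})$.

Finally, we show that the best success probability with $\lfloor\kappa\ln n\rfloor$ queries, $0<\kappa<1/\pi$, equals $n^{-\mathcal E(\kappa)}$ up to a factor $O(\ln n)$, where
\begin{equation}\label{exponent}
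\mathcal E(\kappa)=\frac2\pi\arccos(\pi\kappa)-2\kappa\arccosh\frac1{\pi\kappa}.
\end{equation}
To our knowledge, these three results are new.

\subsection{Organization of the Paper}

The query model and the required facts about the HT are collected in \S\ref{II}. Comparisons are related to HT pairs in \S\ref{III}. A self-similar pair is constructed in \S\ref{IV} and turned into an exact algorithm in \S\ref{V}. The lower bounds are derived in \S\ref{VI}, and the exponent \eqref{exponent} in \S\ref{VII}. We conclude in \S\ref{VIII}. The longer proofs are in the Appendix.

\section{PRELIMINARIES}\label{II}

We write $j=\sqrt{-1}$ and $\hat f(\omega)=\int f(x)\e^{-j\omega x}\dd x$. Integrals without limits are over $\R$, and inner products are linear in the first argument. The letter $C$ denotes positive absolute constants that may change from line to line. Throughout, $n\geqslant2$.

\subsection{Hilbert Transform and Analytic Functions}

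The HT is the unitary convolution operator $\HT$ on $\mathrm L^2(\R)$ with kernel $1/\pi\omega$. We apply it to functions of the frequency variable. Let $\mathrm H^1$ and $\mathrm H^2$ be the Hardy spaces of the upper half-plane. The following properties are classical; see \cite{Gar} for the second.
\begin{itemize}
\item \textit{Sign Modulation}: For $f\in\mathrm L^2(\R)$, the Fourier transform of $\sign(x)f(x)$ is $-j\HT\hat f$.
\item \textit{One-Sided Factorization}: The space $\mathrm H^2$ consists of the functions $\hat f$ for which $f\in\mathrm L^2(\R)$ vanishes on $x>0$. Every function in $\mathrm H^1$ is the product of two functions in $\mathrm H^2$ that have the same modulus on $\R$.
\item \textit{Homogeneous Functions}: For $0<\re z<1$,
\begin{equation}\label{homog}
\HT\{|\omega|^{-z}\}=\tan(\pi z/2)\,\sign(\omega)\,|\omega|^{-z}.
\end{equation}
Thus $F\mapsto\sign\cdot\HT F$ acts on even functions in $\mathrm L^2(\R)$ by multiplying the Mellin transform by $\tan(\pi z/2)$ on the line $\re z=1/2$.
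\end{itemize}

\subsection{Query Algorithms and Gram Matrices}

The target is an integer $t\in\{0,\ldots,n-1\}$. An algorithm acts on a finite-dimensional Hilbert space with orthogonal projections $\Pi_0,\ldots,\Pi_{n-1}$ that sum to the identity. A query is the operator
\begin{equation}\label{oracle}
O_t=\sum_{m=0}^{n-1}\sign\big(m+\tfrac12-t\big)\,\Pi_m .
\end{equation}
This is the usual phase form of a query to a sorted bit string. It acts trivially on the range of $\Pi_{n-1}$, which we call the \textit{idle} subspace.

A $T$-query algorithm consists of a unit vector $\psi_0$, unitaries $U_1,\ldots,U_T$, and a projective measurement $E_0,\ldots,E_{n-1}$, none of which depends on $t$. Its states are $\psi_0^t=\psi_0$ and $\psi^t_{k+1}=U_{k+1}O_t\psi^t_k$. It finds $t$ with probability $\|E_t\psi_T^t\|^2$. We denote by $p(n,T)$ the supremum, over all $T$-query algorithms, of this probability averaged over $t$. Since idle queries can be added, $p(n,T)$ is non-decreasing in $T$.

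Following Barnum, Saks and Szegedy \cite{BSS}, we describe algorithms by Gram matrices. We write $G\to G'$ if there are vectors $v_0,\ldots,v_{n-1}$ in some Hilbert space, equipped with projections $\Pi_m$, such that
\[
G(s,t)=\langle v_s,v_t\rangle,\qquad G'(s,t)=\langle O_sv_s,O_tv_t\rangle .
\]
The range of $\Pi_m$ can be replaced by the span of the $n$ vectors $\Pi_mv_t$, so the space can always be taken to be $\mathbb C^n\otimes\mathbb C^n$. In this space, two families with the same Gram matrix differ by a unitary, and so consecutive steps can be joined. Moreover, if $G-\epsilon I$ is positive semidefinite, then $G$ is the Gram matrix of vectors $\sqrt\epsilon\,e_t\oplus v'_t$ with $e_t$ orthonormal. Writing $J$ for the all-ones matrix, we obtain:

\begin{proposition}\label{gram}
If $J\to G_1\to\cdots\to G_T$ and $G_T-\epsilon I$ is positive semidefinite, then some $T$-query algorithm finds every target with probability at least $\epsilon$. If $G_T=I$, the algorithm is exact.
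\end{proposition}

\section{HILBERT TRANSFORM AND COMPARISONS}\label{III}

As in \cite{FGGS}, we use states that depend on the target by translation. For an integrable function $P\geqslant0$, let
\[
G[P](s,t)=\int P(\omega)\,\e^{-j\omega(s-t)}\dd\omega .
\]
Given $f,g\in\mathrm L^2(\R)$, consider the vectors $v_t=(f(\cdot-t),g(\cdot-t))$ in $\mathrm L^2(\R)\oplus\mathrm L^2(\R)$. For $m\leqslant n-2$, let $\Pi_m$ restrict the first component to the interval $(m,m+1)$ and annihilate the second. Everything else is idle.

For $x\in(m,m+1)$ we have $\sign(m+\frac12-t)=\sign(x-t)$. Hence $O_t$ multiplies the first component by $\sign(x-t)$, up to a change of sign on $x<0$ that does not depend on $t$. The sign-modulation property now gives the following result.

\begin{proposition}\label{pair}\emph{(Comparisons as HT Pairs)}
Let $f,g\in\mathrm L^2(\R)$, and put
\begin{equation}\label{moduli}
2\pi P=|\hat f|^2+|\hat g|^2,\qquad 2\pi P'=|\HT\hat f|^2+|\hat g|^2 .
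\end{equation}
Then $G[P]\to G[P']$.
\end{proposition}

It remains to decide which spectra have the form \eqref{moduli}. By an \textit{autocorrelation} we mean a real, even, continuous and integrable function $a(x)$ whose spectrum $P=\hat a/2\pi$ is non-negative and integrable. In this case $G[P](s,t)=a(s-t)$. With two autocorrelations $a$ and $a'$ we associate the analytic signal of the difference of their spectra,
\begin{equation}\label{Phi}
\Phi(\omega)=\frac1\pi\int_0^\infty\big(a(x)-a'(x)\big)\e^{j\omega x}\dd x=(P-P')+j\HT(P-P').
\end{equation}
The criterion we need is the following (see \S\ref{A1} for the proof).

\begin{theorem}\label{criterion}\emph{(HT Pairs with Prescribed Spectra)}
Suppose that $|\Phi|\leqslant P+P'$ or, equivalently, that
\begin{equation}\label{cond}
|\HT(P-P')|\leqslant2\sqrt{PP'} .
\end{equation}
Then \eqref{moduli} holds for some $f,g\in\mathrm L^2(\R)$, and hence $G[P]\to G[P']$.
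\end{theorem}

\textit{Remark}: The factorization behind this theorem is a continuous counterpart of the polynomial factorization in \cite{FGGS}. Condition \eqref{cond} is dual to the Cotlar--Sadosky description of two-weight inequalities for the HT \cite{CS}. We shall see in \S\ref{VI} that every algorithm, translation-invariant or not, obeys the same inequality.

\section{SELF-SIMILAR HT PAIRS}\label{IV}

We now look for an autocorrelation that satisfies \eqref{cond} together with its own dilate. The building blocks are the exponentials $\e^{-\sigma|x|}$, for which
\begin{equation}\label{lorentz}
\frac1\pi\int_0^\infty\e^{-\sigma x}\e^{j\omega x}\dd x=\frac{\sigma+j\omega}{\pi(\sigma^2+\omega^2)} .
\end{equation}
If $\sigma=\e^\xi$ and $\omega=\e^y$, the right side multiplied by $2\pi\omega$ equals
\[
\sech(y-\xi)+j\big(1+\tanh(y-\xi)\big).
\]
For a compactly supported probability distribution $\mu$ of logarithmic scales, define
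\begin{equation}\label{amu}
a_\mu(x)=\int\exp(-\e^\xi|x|)\dd\mu(\xi).
\end{equation}
Take $a(x)=a_\mu(\e^{-c}x)$ and $a'(x)=a_\mu(\e^{c}x)$ with $c>0$, and set
\[
\rho=\sech\ast\,\mu,\qquad A_c(u)=\tanh(u+c)-\tanh(u-c).
\]
At $\omega=\e^y$, the products of $2\pi\omega$ with $P$, $P'$ and $\im\Phi$ are $\rho(y+c)$, $\rho(y-c)$ and $(A_c\ast\mu)(y)$, respectively. Negative frequencies follow by symmetry. Condition \eqref{cond} therefore becomes
\begin{equation}\label{twoscale}
(A_c\ast\mu)(y)\leqslant2\sqrt{\rho(y+c)\,\rho(y-c)}\qquad\text{for all }y\in\R .
\end{equation}
Since \eqref{cond} is invariant under dilations, \eqref{twoscale} allows one query to carry $a_\mu(bx)$ to $a_\mu(\e^{2c}bx)$, for every $b>0$.

A point mass satisfies \eqref{twoscale} exactly when $\sinh c\leqslant1$, which allows a dilation by $3+2\sqrt2$. On the other hand, integrating \eqref{twoscale} and using the Cauchy--Schwarz inequality gives $4c\leqslant2\pi$. The next theorem, proved in \S\ref{A2}, shows that this limit can be approached at a quadratic rate in the width of $\mu$.

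\begin{theorem}\label{selfsimilar}\emph{(Self-Similar Pair)}
Let $0<\delta\leqslant1/2$, $N=500$ and $W=\pi N/(2\delta)$. Let $\mu$ be the probability density proportional to $\cos^N(\delta\xi/N)$ on $|\xi|<W$, and zero elsewhere. Then \eqref{twoscale} holds with $2c=\pi(1-\delta^2/2)$.
\end{theorem}

\section{EXACT SEARCH}\label{V}

\textit{Initialization}: The algorithm starts from $J$, which must first be converted exactly into a mixture of slowly decaying exponentials. Two queries suffice (proof in \S\ref{A3}).

\begin{proposition}\label{init}
There is an absolute constant $\gamma\in(0,1]$ with the following property. If $a(x)=\int\e^{-\sigma|x|}\dd\nu(\sigma)$, where $\nu$ is a probability measure on a compact subset of $(0,\gamma/n]$, then $J\to G_1\to\big(a(s-t)\big)_{s,t}$ for some $G_1$.
\end{proposition}

\textit{Termination}: Suppose next that $a$ is even, $a(0)=1$, and $0\leqslant a(x)\leqslant3^{-|x|}$. Then the numbers $r_t=1-\sum_{s\neq t}a(s-t)$ are non-negative. Take orthonormal vectors $e_t$, $e_{ss'}$ and $e'_{ss'}$, for $s<s'$. Place $e_{ss'}$ in the range of $\Pi_s$, and let the others be idle. The vectors
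\[
v_t=\sqrt{r_t}\,e_t+\sum_{s<s',\ t\in\{s,s'\}}\sqrt{a(s'-s)/2}\;(e_{ss'}+e'_{ss'})
\]
have Gram matrix $(a(s-t))$. The queries $O_s$ and $O_{s'}$ act on $e_{ss'}$ with opposite signs and both fix $e'_{ss'}$. The vectors $O_tv_t$ are therefore orthonormal, that is,
\begin{equation}\label{finish}
\big(a(s-t)\big)_{s,t}\to I .
\end{equation}

\textit{Number of Queries}: Let $\mu$, $W$ and $c$ be as in Theorem \ref{selfsimilar}. Put $b=\gamma\e^{-W}/n$ and $a_k(x)=a_\mu(\e^{2ck}bx)$. The function $a_0$ is a mixture of exponentials with rates at most $\gamma/n$, so it is reached in two queries. Each passage from $a_k$ to $a_{k+1}$ takes one query. All the rates in $a_K$ are at least $\ln3$ when
\[
K=\left\lceil\frac{\ln n+2W+\ln(\gamma^{-1}\ln3)}{\pi(1-\delta^2/2)}\right\rceil,
\]
and then \eqref{finish} applies. By Proposition \ref{gram},
\[
T_0(n)\leqslant K+3\leqslant\frac1\pi\ln n+C\big(\delta^2\ln n+\delta^{-1}\big).
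\]
The choice $\delta=\min\{1/2,(\ln n)^{-1/3}\}$ gives the upper bound in \eqref{main}.

\begin{theorem}\label{upper}\emph{(Exact Search)}
For all $n\geqslant2$, we have $T_0(n)\leqslant\frac1\pi\ln n+C(\ln n)^{1/3}$.
\end{theorem}

\section{LOWER BOUNDS}\label{VI}

Consider an arbitrary $T$-query algorithm with average success probability $p$. We expand its states in translates of the B-spline of degree zero. Specifically, let $\Psi_k(x)=n^{-1/2}\psi_k^t$ for $|x-t|<1/2$ and $t=0,\ldots,n-1$, and let $\Psi_k(x)=0$ elsewhere. The spectra
\[
P_k(\omega)=\frac1{2\pi}\|\widehat\Psi_k(\omega)\|^2
\]
are probability densities that decay as $O(\omega^{-2})$. The first one is
\[
P_0(\omega)=nB(n\omega),\qquad\text{where}\quad B(\omega)=\frac1{2\pi}\Big(\frac{\sin(\omega/2)}{\omega/2}\Big)^2 .
\]
The spectrum thus starts at frequencies of order $1/n$. The following proposition, proved in \S\ref{A4}, limits its motion and shows that it has to reach frequencies of order one.

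\begin{proposition}\label{spectral}\emph{(Spectral Constraints)}
For $0\leqslant k<T$ there is a real function $h_k$, with $|h_k|\leqslant2\sqrt{P_kP_{k+1}}$, such that
\begin{equation}\label{moment}
\int|\omega|^\lambda(P_{k+1}-P_k)\dd\omega=\tan\frac{\pi\lambda}2\int|\omega|^\lambda h_k\dd\omega
\end{equation}
for all complex $\lambda$ with $0<\re\lambda<1$. Moreover, for every measurable function $w$ that is positive almost everywhere,
\begin{equation}\label{success}
p\leqslant\int wP_T\dd\omega\int\frac Bw\dd\omega .
\end{equation}
\end{proposition}

\subsection{Arbitrary Error Probability}

We first take $\lambda\in(0,1)$ real, which yields an argument in the spirit of the multiplicative adversary method \cite{Spa}. Put $\theta=\pi\lambda/2$ and $M_k=\int|\omega|^\lambda P_k\dd\omega$. By \eqref{moment} and the Cauchy--Schwarz inequality, $M_{k+1}-M_k\leqslant2\tan\theta\,\sqrt{M_kM_{k+1}}$. Solving this quadratic inequality gives
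\[
\frac{M_{k+1}}{M_k}\leqslant(\sec\theta+\tan\theta)^2=\frac{1+\sin\theta}{1-\sin\theta}.
\]
We combine this with \eqref{success} for $w=|\omega|^\lambda$, and with the standard integrals
\[
\int|\omega|^{\pm\lambda}B\dd\omega=\frac1{\Gamma(2\mp\lambda)\cos\theta}.
\]
The reflection formula for $\Gamma$ then leads to the following bound.

\begin{theorem}\label{converse}\emph{(Strong Converse)}
For all $n$, $T$ and $0<\lambda<1$, with $\theta=\pi\lambda/2$,
\begin{equation}\label{pbound}
p(n,T)\leqslant\frac{\tan\theta}{\theta\,(1-\lambda^2)}\;n^{-\lambda}\Big(\frac{1+\sin\theta}{1-\sin\theta}\Big)^{T}.
\end{equation}
\end{theorem}

For $\lambda\leqslant1/2$, the right side is at most $C\exp(-\lambda(\ln n-\pi T)+C\lambda^3T)$. Suppose that $\pi T\leqslant\ln n$ and that $n$ is large, and take $\lambda=(\ln n)^{-1/3}$. Then $p(n,T)\geqslant1-\varepsilon$ forces
\[
\ln n-\pi T\leqslant(\ln n)^{1/3}\Big(C+\ln\frac1{1-\varepsilon}\Big).
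\]
Together with Theorem \ref{upper}, this gives:

\begin{corollary}
For every fixed $\varepsilon\in[0,1)$, we have $T_\varepsilon(n)=\frac1\pi\ln n+O((\ln n)^{1/3})$.
\end{corollary}

\subsection{The Second-Order Term}

Real exponents cannot give more than $T_0(n)\geqslant\frac1\pi\ln n$ in \eqref{pbound}. To detect dispersion, we use weights that oscillate in $\ln|\omega|$ and change at each query. Let
\[
\tau(\lambda)=\frac{1+\tan(\pi\lambda/2)}{1-\tan(\pi\lambda/2)} .
\]
For finitely many exponents with $0<\re\lambda_i<1/2$, and complex coefficients $b_i$, define
\begin{equation}\label{weights}
w_k(\omega)=\re\sum_i b_i\,|\omega|^{\lambda_i}\,\tau(\lambda_i)^{-k}.
\end{equation}
Note that $(\tau^{-k}+\tau^{-k-1})\tan(\pi\lambda/2)=\tau^{-k}-\tau^{-k-1}$. Hence \eqref{moment} implies
\[
\int(w_k+w_{k+1})(P_{k+1}-P_k)\dd\omega=\int(w_k-w_{k+1})h_k\dd\omega .
\]
If $w_{k+1}\leqslant w_k$, the right side is at most $\int(w_k-w_{k+1})(P_k+P_{k+1})\dd\omega$. After cancellation, this reads $\int w_{k+1}P_{k+1}\dd\omega\leqslant\int w_kP_k\dd\omega$. We chain these inequalities and apply \eqref{success}.

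\begin{proposition}\label{monotone}
If the weights \eqref{weights} satisfy $w_0\geqslant w_1\geqslant\cdots\geqslant w_T>0$ for $\omega\neq0$, then
\[
p(n,T)\leqslant\int w_0(\omega)\,nB(n\omega)\dd\omega\int\frac{B(\omega)}{w_T(\omega)}\dd\omega .
\]
\end{proposition}

One real and one complex exponent, both of size $T^{-1/3}$, are enough for the next result (see \S\ref{A5}).

\begin{theorem}\label{second}\emph{(Second-Order Lower Bound)}
For all sufficiently large $n$, and all $T\leqslant\frac1\pi\ln n+\frac18(\ln n)^{1/3}$, we have $p(n,T)<39/40$.
\end{theorem}

Theorems \ref{upper} and \ref{second} establish \eqref{main}.

\section{SEARCH WITH FEWER QUERIES}\label{VII}

Let $T=\lfloor\kappa\ln n\rfloor$ with $0<\kappa<1/\pi$. In \eqref{pbound}, choose $\lambda$ so that $\cos\theta=\pi\kappa$. Since
\begin{equation}\label{Ekappa}
\lambda-\kappa\ln\frac{1+\sin\theta}{1-\sin\theta}=\mathcal E(\kappa),
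\end{equation}
we obtain $p(n,T)=O(n^{-\mathcal E(\kappa)})$. In this regime it is best to let the state disperse. We show in \S\ref{A6} that plain iteration of the HT attains the bound up to a logarithmic factor.

\begin{theorem}\label{rate}\emph{(Success Exponent)}
For $0<\kappa<1/\pi$ there is a constant $C_\kappa$ such that, for all large $n$,
\[
\frac{n^{-\mathcal E(\kappa)}}{C_\kappa\ln n}\leqslant p\big(n,\lfloor\kappa\ln n\rfloor\big)\leqslant C_\kappa\,n^{-\mathcal E(\kappa)} .
\]
The lower bound is achieved on every target.
\end{theorem}

\subsection{Discussion}

\begin{itemize}
\item \emph{Localization and Speed}: A state that occupies a range $W$ of logarithmic scales advances by $\pi-O(W^{-2})$ per query, and must travel an extra distance of order $W$. The exponent $1/3$ balances these two costs. Theorem \ref{second} shows that no algorithm does better in order of magnitude.
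\item \emph{Adversary Bounds}: By \cite{CL}, the adversary method stops at $\frac1\pi\ln n+O(1)$. Proposition \ref{monotone} goes further because its weights depend on the number of queries already made.
\item \emph{Scope}: We count queries only, and make no claim about the gate complexity of the unitaries. The constants $1/8$, $1/40$ and $500$ have not been optimized.
\end{itemize}

\section{CONCLUDING REMARKS}\label{VIII}

We have treated a comparison query as the formation of an HT pair, and reduced ordered search to the inequality \eqref{cond} between consecutive spectra. A self-similar solution of this inequality gave an exact algorithm. Testing the same inequality against real and complex powers of the frequency gave lower bounds that match it through the order of the second term, and determined the success exponent below the threshold $\frac1\pi\ln n$. We have not determined the coefficient of $(\ln n)^{1/3}$ in \eqref{main}, nor shown that it has a limit.

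\section{APPENDIX}

\subsection{Proof of Theorem \ref{criterion}:}\label{A1}

The two hypotheses are equivalent because $(P+P')^2-(P-P')^2=4PP'$. By \eqref{Phi}, $\Phi$ extends to a bounded analytic function in the upper half-plane. Its boundary values are integrable by hypothesis, so $\Phi\in\mathrm H^1$. Write $\Phi=4uv$, with $u,v\in\mathrm H^2$ and $|u|=|v|$ on $\R$.

There are functions $f_-,f_+\in\mathrm L^2(\R)$, supported on $x\leqslant0$ and $x\geqslant0$ respectively, such that $\hat f_-=\sqrt{2\pi}\,u$ and $\hat f_+=\sqrt{2\pi}\,\bar v$. For $f=f_-+f_+$ we have
\[
\frac{|\hat f|^2}{2\pi}=|u+\bar v|^2=\frac{|\Phi|+P-P'}2,\qquad
\frac{|\HT\hat f|^2}{2\pi}=|u-\bar v|^2=\frac{|\Phi|-P+P'}2 .
\]
Choose $g$ with $|\hat g|^2=\pi(P+P'-|\Phi|)$, which is non-negative and integrable. Then \eqref{moduli} holds, and Proposition \ref{pair} applies.

\subsection{Proof of Theorem \ref{selfsimilar}:}\label{A2}

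On $(-W,W)$, write $\mu=\e^{-V}$ and $\Lambda(\xi)=\delta/\cos(\delta\xi/N)$. Then
\[
V'=\delta\tan(\delta\xi/N),\qquad\Lambda^2=(V')^2+\delta^2,\qquad V''=\Lambda^2/N .
\]
The function $1/\Lambda$ is Lipschitz with constant $1/N$, and vanishes at $\pm W$. Let $y_1$ be the point at which $V'=1$. By symmetry, it suffices to prove \eqref{twoscale} for $y\geqslant0$.

Fix $y\in[0,y_1]$ first. Put $\lambda=V'(y)\in[0,1]$, $\theta=\pi\lambda/2$ and $\Lambda=\Lambda(y)<2$. Quotients at $\lambda=0$ are understood as limits.

\textit{The left side}: Since $V$ is convex, $\mu(\xi)\leqslant\mu(y)\e^{-\lambda(\xi-y)}$ for all real $\xi$. The kernel $A_c$ is the convolution of $\sech^2$ with the indicator of $[-c,c]$, and $\int\sech^2(u)\e^{\lambda u}\dd u=\pi\lambda/\sin\theta$. Therefore, for every $y'\in\R$,
\begin{equation}\label{left}
\begin{split}
(A_c\ast\mu)(y')&\leqslant\mu(y)\,\e^{-\lambda(y'-y)}\,\frac{2\pi\sinh(c\lambda)}{\sin\theta}\\
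&\leqslant2\pi\mu(y)\,\e^{-\lambda(y'-y)}\Big(1-\frac{\delta^2}2\Big)\frac{\sinh\theta}{\sin\theta}.
\end{split}
\end{equation}
The last step uses $c\lambda=(1-\delta^2/2)\theta$ and the convexity of $\sinh$ on $[0,\infty)$.

\textit{The right side}: Put $R=N/(4\Lambda)$, so that $R>c$. For $|v|\leqslant2R$, the Lipschitz property shows that $y+v\in(-W,W)$ and $\Lambda(y+v)\leqslant2\Lambda$. Thus $V''\leqslant4\Lambda^2/N$ on this interval, and
\[
\mu(y+v)\geqslant\mu(y)\exp\big(-\lambda v-2\Lambda^2v^2/N\big).
\]
We insert this in $\rho(y\pm c)\geqslant\int_{-R}^R\sech(u)\,\mu(y\pm c-u)\dd u$. The Cauchy--Schwarz inequality and the symmetry of the interval give
\[
\sqrt{\rho(y+c)\rho(y-c)}\geqslant\mu(y)\int_{-R}^R\sech(u)\cosh(\lambda u)\,\e^{-2\Lambda^2(u^2+c^2)/N}\dd u .
\]
Now $\cosh(\lambda u)\geqslant q_\lambda(u):=1+\lambda^2u^2/2+\lambda^4u^4/24$. Also, for every real $u$,
\[
\mathbf 1_{\{|u|\leqslant R\}}\,\e^{-2\Lambda^2(u^2+c^2)/N}\geqslant1-\frac{2\Lambda^2}N(u^2+c^2)-\frac{u^2}{R^2}\geqslant1-\frac{\Lambda^2}N(3u^2+5).
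\]
The moments of orders $0,2,4,6$ of the density $\pi^{-1}\sech u$ are $1$, $(\pi/2)^2$, $5(\pi/2)^4$ and $61(\pi/2)^6$. They give $\pi^{-1}\int\sech(u)\,q_1(u)(3u^2+5)\dd u<200$. Since $q_\lambda\leqslant q_1$ and $N=500$, we find
\[
\frac{\sqrt{\rho(y+c)\rho(y-c)}}{\pi\mu(y)}\geqslant1+\frac{\theta^2}2+\frac{5\theta^4}{24}-\frac25(\lambda^2+\delta^2).
\]

\textit{Comparison}: The product formulas for $\sinh$ and $\sin$ show that $\sinh\theta/\sin\theta=1+\theta^2/3+\cdots$ has non-negative Taylor coefficients. The inequality
\[
\frac{\sinh\theta}{\sin\theta}\leqslant1+\frac{\theta^2}3+\frac{5\theta^4}{24}
\]
holds at $\theta=\pi/2$, where the two sides are $2.30\ldots$ and $3.09\ldots$, and hence holds on $[0,\pi/2]$. As $\theta^2/6\geqslant2\lambda^2/5$, it follows that
\begin{equation}\label{right}
\frac{\sqrt{\rho(y+c)\rho(y-c)}}{\pi\mu(y)}\geqslant\frac{\sinh\theta}{\sin\theta}-\frac25\delta^2\geqslant\Big(1-\frac{\delta^2}2\Big)\frac{\sinh\theta}{\sin\theta}.
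\end{equation}
Taking $y'=y$ in \eqref{left} proves \eqref{twoscale} on $[0,y_1]$.

For $y'>y_1$, we use \eqref{left} and \eqref{right} at $y=y_1$, where $\lambda=1$. They give
\[
(A_c\ast\mu)(y')\leqslant2\e^{-(y'-y_1)}\sqrt{\rho(y_1+c)\rho(y_1-c)} .
\]
Since $\sech(u+v)\geqslant\e^{-v}\sech u$ for $v\geqslant0$, we have $\rho(y'\pm c)\geqslant\e^{-(y'-y_1)}\rho(y_1\pm c)$. This proves \eqref{twoscale} at $y'$.

\subsection{Proof of Proposition \ref{init}:}\label{A3}

Let $\bar\sigma=\int\sigma\dd\nu\leqslant1/n$. Query a fixed unit vector $v$ with $\|\Pi_mv\|^2=\bar\sigma/2$ for $m\leqslant n-2$, the remaining weight being idle. The queries $O_s$ and $O_t$ differ at exactly $|s-t|$ indices. Hence $J\to G_1$, with $G_1(s,t)=1-\bar\sigma|s-t|$.

Fix an even smooth function $\chi$ that equals one on $[-1,1]$ and vanishes outside $[-2,2]$. Put
\[
r_\sigma(x)=\chi(x/n)\big(\e^{-\sigma|x|}-1+\sigma|x|\big),\qquad \tilde a=a-\int r_\sigma\dd\nu(\sigma).
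\]
Then $\tilde a(s-t)=G_1(s,t)$. On $[0,2n]$ we have $|r_\sigma|\leqslant C\sigma^2n^2$ and $|r_\sigma''|\leqslant C\sigma^2$, and also $r_\sigma(0)=r'_\sigma(0)=0$. Estimating directly, and after two integrations by parts, we obtain
\[
\Big|\int_0^\infty r_\sigma(x)\e^{j\omega x}\dd x\Big|\leqslant\frac{C\sigma^2n}{n^{-2}+\omega^2}\leqslant\frac\sigma{\sigma^2+\omega^2},
\]
provided that $\sigma n\leqslant\gamma:=\min(1,1/C)$.

Let $P$ be the spectrum of $a$, and let $\Phi$ be the function \eqref{Phi} for the pair $(\tilde a,a)$. Integrating against $\nu$ and using \eqref{lorentz} gives $|\Phi|\leqslant P$. The spectrum $\tilde P=P+\re\Phi$ of $\tilde a$ is therefore non-negative and integrable, and $|\Phi|\leqslant\tilde P+P$. Theorem \ref{criterion} supplies the second query.

\subsection{Proof of Proposition \ref{spectral}:}\label{A4}

Let $L_m$ and $R_m$ be the restrictions of $\Pi_m\Psi_k$ to $x<m+\frac12$ and $x>m+\frac12$. By \eqref{oracle},
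\[
\Psi_k=\sum_m(L_m+R_m),\qquad\Psi_{k+1}=U_{k+1}\sum_m(L_m-R_m).
\]
Terms with different $m$ take values in orthogonal subspaces. The function
\[
\Phi_k(\omega)=\frac2\pi\sum_m\langle\hat L_m(\omega),\hat R_m(\omega)\rangle
\]
therefore satisfies $\re\Phi_k=P_k-P_{k+1}$ and
\[
|\Phi_k|\leqslant\frac1\pi\sum_m\big(\|\hat L_m\|^2+\|\hat R_m\|^2\big)=P_k+P_{k+1}.
\]
Consequently, $h_k=\sign(\omega)\im\Phi_k$ obeys $|h_k|\leqslant2\sqrt{P_kP_{k+1}}$.

Since $L_m$ lies to the left of $R_m$, the function $\Phi_k$ is the product of $B(\omega)$ and a finite linear combination of the exponentials $\e^{jd\omega}$ with integers $d\geqslant1$. It is thus entire, and is $O((1+|\omega|)^{-2})$ in the closed upper half-plane. By Cauchy's theorem, $\int(-j\omega)^\lambda\Phi_k\dd\omega=0$ for $0<\re\lambda<1$, with the principal branch of the power. On the real line,
\[
(-j\omega)^\lambda=|\omega|^\lambda\Big(\cos\frac{\pi\lambda}2-j\sign(\omega)\sin\frac{\pi\lambda}2\Big).
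\]
Adding the identity for $\lambda$ to the complex conjugate of the identity for $\bar\lambda$ gives \eqref{moment}.

For \eqref{success}, define $\Theta$ in the same way as $\Psi_T$, with $E_t\psi^t_T$ in place of $\psi^t_T$. Then $\int\langle\Psi_T,\Theta\rangle\dd x=p$. The vectors $E_t\psi_T^t$ are mutually orthogonal, so $\|\widehat\Theta\|^2=2\pi pB$. Plancherel's identity gives $p\leqslant\int\sqrt{pBP_T}\dd\omega$, and \eqref{success} follows from the Cauchy--Schwarz inequality.

\subsection{Proof of Theorem \ref{second}:}\label{A5}

By monotonicity we may take $T=\lfloor\frac1\pi\ln n+\frac18(\ln n)^{1/3}\rfloor$. All limits below are as $n\to\infty$. Put $\eta=(6/(\pi^2T))^{1/3}$. Then
\[
\eta\,(\pi T-\ln n)\to d_0:=\frac\pi8\Big(\frac6\pi\Big)^{1/3}=0.487\ldots
\]
Let $\zeta_1=1/20$ and $\zeta_2=1/20+j$. Set $\lambda_i=\eta\zeta_i$ and $\tau_i=\tau(\lambda_i)$, and use the weights
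\[
w_k(\omega)=(n|\omega|)^{\lambda_1}\tau_1^{-k}-\frac1{40}\re\Big[(n|\omega|)^{\lambda_2}\tau_2^{-k}\Big].
\]
Near the origin, $\ln\tau(\lambda)=\pi\lambda+\pi^3\lambda^3/6+O(|\lambda|^5)$. Hence, uniformly for $0\leqslant k\leqslant T$,
\begin{equation}\label{disp}
k\ln\tau_i=\pi k\eta\zeta_i+\pi\zeta_i^3\,k/T+o(1).
\end{equation}
We also have $\zeta_2^3-\zeta_1^3=-3/20-j(1-3/400)$.

\textit{Monotonicity}: By \eqref{disp}, the ratio of the modulus of the second term of $w_k$ to the first term is at most $\frac1{40}\e^{3\pi/20}+o(1)<0.041$, uniformly in $k$ and $\omega$. In the difference $w_k-w_{k+1}$, this bound is multiplied by
\[
\frac{|1-\tau_2^{-1}|}{1-\tau_1^{-1}}\to\frac{|\zeta_2|}{\zeta_1}=\sqrt{401}<20.1 .
\]
The product is less than one. For large $n$ we therefore have $w_0\geqslant\cdots\geqslant w_T>0$. Moreover, $1/w_T\leqslant C|\omega|^{-\lambda_1}$, because $n^{\lambda_1}\tau_1^{-T}$ has a positive limit by \eqref{disp}.

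\textit{The two integrals}: After the substitution $n\omega\mapsto\omega$, dominated convergence gives
\[
\int w_0(\omega)\,nB(n\omega)\dd\omega\to1-\frac1{40}.
\]
By \eqref{disp}, $n^{\lambda_i}\tau_i^{-T}\to\exp(-d_0\zeta_i-\pi\zeta_i^3)$. Thus, for each $\omega\neq0$, $w_T(\omega)$ converges to the constant
\[
w_\infty=\e^{-d_0/20-\pi/8000}\Big[1+\frac1{40}\,\e^{3\pi/20}\cos\Big(d_0+\frac{3\pi}{400}\Big)\Big].
\]
Here $d_0+3\pi/400<\pi/6$ and $\e^{3\pi/20}>1.6$, so $w_\infty>1.034\,\e^{-0.025}>1$. Since $B/w_T\leqslant C(1+|\omega|^{-1/2})B$, we obtain $\int B/w_T\dd\omega\to1/w_\infty$. Proposition \ref{monotone} now gives
\[
\limsup_{n\to\infty} p(n,T)\leqslant\frac{39}{40\,w_\infty}<\frac{39}{40}.
\]

\subsection{Proof of Theorem \ref{rate}:}\label{A6}

Only the lower bound remains to be proved. Put $\sigma=\gamma/n$ and $K=\lfloor\kappa\ln n\rfloor-2$, and define the even functions
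\[
F_0(\omega)=\sqrt{\frac{\sigma}{\pi(\sigma^2+\omega^2)}},\qquad F_{k+1}(\omega)=\sign(\omega)\,\HT F_k(\omega).
\]
The spectrum of $\e^{-\sigma|x|}$ is $|F_0|^2$. By Proposition \ref{init}, and Proposition \ref{pair} with $g=0$, the matrix $G[|F_K|^2]$ is reached in $K+2$ queries.

The Mellin transform of $(1+\omega^2)^{-1/2}$ is
\[
\mathcal M(z)=\frac{\Gamma(z/2)\,\Gamma((1-z)/2)}{2\sqrt\pi},\qquad0<\re z<1 .
\]
It decays exponentially as $|\im z|\to\infty$, while $\tan(\pi z/2)$ is bounded on closed substrips. By \eqref{homog} and a shift of contour, for $\omega>0$ and any $z_0\in(0,1)$,
\[
F_K(\omega)=\frac1{2\pi\sqrt{\pi\sigma}}\int\mathcal M(z)\,\tan^K(\pi z/2)\,(\omega/\sigma)^{-z}\dd u,\qquad z=z_0+ju .
\]

Let $\lambda$ and $\theta=\pi\lambda/2$ satisfy $\cos\theta=\pi\kappa$, and take $z_0=(1+\lambda)/2$. For $1\leqslant\omega\leqslant1+2\pi$ we can write $\ln(\omega/\sigma)=K/\kappa+b$, where $b$ is bounded uniformly in $n$ and $\omega$. The integrand is then $\mathcal M(z)\e^{-bz}\e^{K\varphi(z)}$, with
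\[
\varphi(z)=\ln\tan(\pi z/2)-z/\kappa .
\]
Since $\varphi'(z)=\pi/\sin(\pi z)-1/\kappa$, we have $\varphi'(z_0)=0$ and $\varphi''(z_0)>0$. Furthermore,
\[
|\tan(\pi z/2)|^2=\frac{\cosh(\pi u)+\sin\theta}{\cosh(\pi u)-\sin\theta}
\]
is strictly decreasing in $|u|$. Laplace's method therefore applies, uniformly for bounded $b$, and shows that the integral equals
\[
(1+o(1))\,\mathcal M(z_0)\,\e^{-bz_0}\,\e^{K\varphi(z_0)}\sqrt{\frac{2\pi}{K\varphi''(z_0)}} .
\]
Here $\mathcal M(z_0)>0$. By \eqref{Ekappa}, $2K\varphi(z_0)=-(1+\mathcal E(\kappa))\ln n+O(1)$. Hence, for a suitable $C_\kappa$ and all large $n$,
\[
2\pi|F_K(\omega)|^2\geqslant\epsilon:=\frac{n^{-\mathcal E(\kappa)}}{C_\kappa\ln n}\qquad\text{on }[1,1+2\pi].
\]
The exponentials $\e^{-j\omega t}$, with $t$ an integer, are orthogonal on this interval. It follows that $G[|F_K|^2]-\epsilon I$ is positive semidefinite, and Proposition \ref{gram} completes the proof.

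\end{document}
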